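\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sS}{{\rm S}}
\newcommand{\rR}{{\rm R}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\dom}{{\rm Dom}}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Dimension-Free Return to Equilibrium\\ in Open Quantum Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the time an $N$-level system needs to thermalize in an Ohmic Bose reservoir. The dynamics is the exact Hamiltonian one, the coupling $\lambda\neq0$ has arbitrary strength, and our constants depend neither on $N$ nor on the level spacing. The relaxation time is governed by one number $\delta$, computed from the small system alone. It measures how nearly an observable can commute with the coupling operator while oscillating at a single frequency. The time lies between $c/(\lambda^2\delta)$ and $C/(\lambda^2\delta^2)$ if the coupling operator has bounded energy bandwidth. For general spin chains and an exponential ultraviolet cutoff, the same holds with another power of $\delta$. It follows that a family of bounded systems relaxes at a uniform rate exactly when it is a quantum expander, and that random matrix systems relax at a rate of order $\lambda^2$ however large they are. Whether a spin chain with one contact thermalizes in polynomial time does not depend on the coupling strength.
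\end{abstract}

\section{Introduction and main results}

A quantum system with $N$ levels, placed in a free Bose field at temperature $1/\beta$, is expected to forget its initial state. Jak\v si\'c and Pillet \cite{JP} proved this {\em return to equilibrium} for the Hamiltonian dynamics of the spin-boson model. Their theorem has been extended by renormalization group, positive commutator and polymer expansion methods \cite{BFS,M,DJ,DK}; see \cite{DJP2} for a recent account. Resonance theory also identifies the decay rates \cite{MSB,M2}. In these works the small system is fixed first and the coupling constant $\lambda$ is then taken small. For two levels, $\lambda$ may be arbitrary if the tunneling is small instead \cite{KMS,KM}. Spectral information at arbitrary coupling is obtained in \cite{Mo}.

Merkli and Song \cite{MS} point out that this order of limits excludes {\em complex} systems. The levels of $n$ spins are spaced by about $n2^{-n}$, so at any fixed coupling the resonances overlap. They analyze the case where all levels form one narrow cluster. Their dimension is still fixed, and their smallness conditions depend on the system. For large systems, relaxation times have been estimated for Lindblad equations, for instance by hypocoercivity \cite{LL}, and Lindblad estimates have been transferred to weakly coupled Hamiltonian dynamics \cite{SSAFR}. At strong coupling, \cite{JCP} gives lower bounds on a robust thermalization time. We are not aware of a published upper bound for the model of \cite{MS} which holds at fixed coupling uniformly in $N$.

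\medskip

Here we prove such a bound, together with a converse, and no parameter needs to be small. The formal Hamiltonian is
$$
H+H_\rR+\lambda\,G\otimes\Phi,
$$
where $H$ and $G$ are self-adjoint matrices on ${\mathbb C}^N$, $N\geq2$, and $\Phi$ is a field operator. Let $\rho=\e^{-\beta H}/\Tr\,\e^{-\beta H}$ and $\|X\|_\beta^2=\Tr(\rho X^*X)$. We show that the speed of relaxation is governed by
\begin{equation}
\delta=\min\Big\{\|[G,X]\|_\beta+\lambda^{-2}\big\|[H,X]-\omega X\big\|_\beta\Big\},
\label{delta}
\end{equation}
where the minimum runs over $\omega\in\R$ and over all matrices $X$ with $\|X\|_\beta=1$ and $\Tr(\rho X)=0$. This is a quantitative form of the Hautus observability test of control theory \cite{Hau}.

We have $\delta>0$ if and only if the multiples of the identity are the only matrices commuting with $H$ and $G$. The condition is clearly necessary. If it holds and $[G,X]=0$, $[H,X]=\omega X$, $X\neq0$, then $X^*X$ is scalar. So $H$ and $H+\omega$ are unitarily equivalent, which forces $\omega=0$, and then $X$ is scalar.

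\medskip

We use the positive temperature representation of \cite{AW,JP}. The reservoir is specified by its spectral density $J$, extended to an odd function on $\R$. Set
$$
k(u)=\Big(\frac{J(u)}{1-\e^{-\beta u}}\Big)^{1/2},\qquad\mbox{so that}\qquad k(-u)=\e^{-\beta u/2}k(u).
$$
The Hilbert space is $\cH=\cH_\sS\otimes{\cal F}(L^2(\R))$. The first factor consists of the $N\times N$ matrices with the Hilbert--Schmidt norm, and the second is the symmetric Fock space, with vacuum $\Omega_\rR$. (For a radial form factor this is the model of \cite{MS}, with the uncoupled angular modes left out.) A one-particle vector is viewed as a function $\hat f$ of the frequency $u$, or as the function $f(x)=(2\pi)^{-1/2}\int\e^{-\ii ux}\hat f(u)\dd u$ of a position $x$. The free evolution $\e^{\ii tu}$ then sends $f$ to its translate $f^t=f(\cdot-t)$. Define $\kappa_s$ by
$$
\hat\kappa_s(u)=\e^{-su}k(u),\quad 0\leq s\leq\beta,\qquad \kappa=\kappa_0,
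$$
and write $\Phi(f)=a^*(f)+a(f)$.

System observables act on $\cH_\sS$ by left multiplication. We denote by $G_s$ the operator of {\em right} multiplication by $\e^{sH}G\e^{-sH}$. The Liouvillian is the self-adjoint operator
\begin{equation}
L=L_0+\lambda\big(G\,\Phi(\kappa)-G_0\,\Phi(\kappa_{\beta/2})\big),\qquad L_0=L_\sS+L_\rR,
\label{L}
\end{equation}
with $L_\sS=[H,\,\cdot\,]$ and $L_\rR=\dd\Gamma(u)$. Observables evolve by $\alpha^t(X)=\e^{\ii tL}X\e^{-\ii tL}$. The uncoupled equilibrium vector is $\Omega_0=\Omega_\sS\otimes\Omega_\rR$, where $\Omega_\sS=\rho^{1/2}$. The coupled KMS state is given by the unnormalized vector $\Omega_\lambda=\e^{-\beta(L_0+\lambda G\Phi(\kappa))/2}\Omega_0$. It lies in the kernel of $L$ and is fixed by the modular conjugation \cite{BFS,DJP}. We write $P$ for the orthogonal projection onto $\Omega_\lambda$, and $\bar P=1-P$.

\medskip
{\bf Assumption A1.} (Analytic Ohmic reservoir) The function $k$ is strictly positive on $\R$. It is analytic in a strip $|{\rm Im}\,u|<3\theta$, with $\theta>0$, and
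$$
\sup_{|y|<3\theta}\int_\R(1+u^2)(1+\e^{-2\beta u})\,|k(u+\ii y)|^2\,\dd u<\infty .
$$

{\bf Assumption A2.} (Locality in energy) We have $\|G\|\leq1$, and $\|\e^{sH}G\e^{-sH}\|\leq M$ for $-\beta\leq s\leq\beta$.
\medskip

Assumption A1 is of the same kind as the analyticity and ultraviolet conditions of \cite{MS}. Positivity of $k(0)$ corresponds to their infrared exponent $-1/2$. Examples are $J(u)=u\,\e^{-bu^2}$ and $J(u)=u/(1+b\cosh au)$, with $b>0$ and $a>\beta$. We say that the {\em cutoff is exponential} if $k(u)\geq c\,\e^{-C|u|}$ on $\R$ for some $c,C>0$. This is so in the second example.

The constant $M$ is independent of the size of the system if $\|H\|$ stays bounded. The same is true if $G$ is local and $H$ is a lattice Hamiltonian with bounded finite-range interactions, provided the lattice is a chain \cite{A}, or the interactions commute, or the temperature is high \cite{BR}.

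Fix an {\em arbitrary} $\lambda_0>0$ and let $0<|\lambda|\leq\lambda_0$. A quantity is called {\em universal} if it depends only on $\beta$, $J$, $\theta$, $M$ and $\lambda_0$. Unless stated otherwise, $c$ and $C$ denote positive universal constants. Let $\Lambda_G$ be the {\em bandwidth} of $G$, that is, the largest difference between two energies of $H$ which are connected by $G$. Set
\begin{equation}
\Lambda=\min\big\{\Lambda_G,\ \tfrac2\beta\log(16M/\delta)\big\}.
\label{Lambda}
\end{equation}
Choosing an eigenvector of $[H,\,\cdot\,]$ in \eqref{delta} shows that $\delta\leq2M$, so $\Lambda\geq0$. Finally, let $W=\Gamma(\e^{-\theta x})$ be the second quantization of multiplication by $\e^{-\theta x}$. It implements the spectral translation $u\mapsto u+\ii\theta$.

\begin{thm}[Dynamics of the total system]
\label{thm1}
Assume A1 and A2. There is a universal non-decreasing function $B:[0,\infty)\to[1,\infty)$ such that the following holds whenever $\delta>0$, with
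$$
\tau=\frac{B(\Lambda)}{\lambda^2\delta^2}.
$$
Zero is a simple eigenvalue of $L$, and $L$ is purely absolutely continuous on ${\rm Ran}\,\bar P$. For $\phi\in\dom(W^{-1})$, $\Psi\in\dom(W)$ and $t\geq t_*:=\theta^{-1}\log2$,
\begin{equation}
\big|\ip{\phi}{(\e^{\ii tL}-P)\Psi}\big|\leq C\,\e^{-t/\tau}\,\|W^{-1}\phi\|\,\|W\Psi\|.
\label{decay}
\end{equation}
If the cutoff is exponential, then $B(\Lambda)\leq C\e^{C\Lambda}$.
\end{thm}

{\bf Discussion.\ } The spectral statement implies that every normal state converges to the coupled equilibrium \cite{JP}. Estimate \eqref{decay} says that a strip of width $1/\tau$ above the real axis is free of resonances. The width is the same for all systems with the same $\delta$, $\Lambda$ and $M$, however many levels they have and however these are arranged.

\medskip
{\bf Reduced dynamics.\ } Start the system in a density matrix $\rho_0$ and the reservoir in its equilibrium state. The reduced density matrix $\rho_t$ satisfies $\Tr(\rho_tX)=\Tr(\rho_0\cT_tX)$, where $\cT_tX$ is the partial expectation of $\alpha^t(X)$ in $\Omega_\rR$. Let $\rho_\infty$ be the reduction of the coupled KMS state to the system. We define
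$$
r(t)=\sup_{\|X\|_\beta=1}\big\|\cT_tX-\Tr(\rho_\infty X)\big\|_\beta
$$
and $\trel=\inf\{t\geq0:\ r(s)\leq\frac12\mbox{ for all }s\geq t\}$.

\begin{thm}[Relaxation time]
\label{thm2}
Assume A1 and A2. For all $t\geq0$ and all $\rho_0$,
\begin{equation}
1-C\lambda^2\delta\,t\leq r(t)\leq C\e^{-t/\tau},\qquad
\|\rho_t-\rho_\infty\|_1\leq C\|\rho^{-1}\|^{1/2}\e^{-t/\tau},
\label{red}
\end{equation}
where $\tau=\infty$ if $\delta=0$. In particular,
\begin{equation}
\frac{c}{\lambda^2\delta}\ \leq\ \trel\ \leq\ \frac{C\,B(\Lambda_G)}{\lambda^2\delta^2}.
\label{cheeger}
\end{equation}
If the cutoff is exponential, then $\trel\leq C\lambda^{-2}\delta^{-p}$ with a universal $p$, whatever the bandwidth.
\end{thm}

{\bf Discussion.\ } 1. Relation \eqref{cheeger} has the form of Cheeger's inequality for Markov chains, although no Markovian approximation is made. For $n$ spins with $\|H\|=O(n)$, the second bound in \eqref{red} shows that every initial state thermalizes within a time $O(n\tau)$.

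2. The power $\delta^2$ in \eqref{cheeger} cannot be improved. Let $H=\sigma H_\sS$, with a fixed irreducible pair $(H_\sS,G)$ and $0<\sigma\leq\lambda^2$. Then $\delta$ is of order $\sigma/\lambda^2$: the lower bound follows by scaling, and the upper bound by testing with $G-\Tr(\rho G)$. So \eqref{cheeger} gives $\trel=O(\lambda^2/\sigma^2)$. This is exactly the slow time scale found in \cite{MS} for small $\lambda$ and $\sigma\to0$.

3. The constants deteriorate as $\lambda_0$, $\beta$ or $M$ grow, and we have not tried to optimize them. We treat a single Ohmic reservoir only.

\medskip
The number $\delta$ does not involve $J$, and it changes by a bounded factor when $\lambda$ is replaced by another non-zero value. Theorem \ref{thm2} therefore has the following immediate consequence.

\begin{cor}[Independence of the coupling]
Consider two reservoirs at the same temperature, satisfying A1 and having exponential cutoffs, with non-zero couplings $\lambda$ and $\lambda'$. There are $C$ and $p$, depending only on these data and on $M$, such that the two relaxation times of any system satisfying A2 obey $\trel'\leq C\,\trel^{\,p}$.
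\end{cor}

Thus a spin chain with one contact which thermalizes in polynomial time at one coupling does so at every non-zero coupling.

\medskip
{\bf Complex systems.\ } Let $\|X\|_2^2=N^{-1}\Tr(X^*X)$ and
$$
g=\min\big\{\|[H,X]\|_2+\|[G,X]\|_2\ :\ \|X\|_2=1,\ \Tr X=0\big\}.
$$
In analogy with the notion for unitary matrices \cite{Has}, we call a family of pairs $(H,G)$ a {\em quantum expander} if $g$ is bounded away from zero on it.

\begin{cor}[Expanders and random matrices]
\label{corexp}
Assume A1.

{\bf (a)} If $\|H\|,\|G\|\leq1$, then $c/g\leq\trel\leq C/(\lambda^2g^4)$. At fixed $\lambda$, a family of such systems has bounded relaxation time if and only if it is a quantum expander.

{\bf (b)} Let $H$ and $G$ be independent GUE matrices with entries of variance $1/(9N)$. With probability at least $1-C\e^{-cN}$ we have, for all $0<|\lambda|\leq\lambda_0$, all $\rho_0$ and all $t\geq0$,
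$$
c\leq\lambda^2\trel\leq C,\qquad \|\rho_t-\rho_\infty\|_1\leq C\sqrt N\,\e^{-c\lambda^2t}.
$$
\end{cor}

In (b) the mean level spacing is of order $1/N$ while $\lambda$ stays fixed. The golden rule order $\lambda^2$ of the rate thus survives arbitrarily strong overlap of the resonances. Our last example has an extensive Hamiltonian. Its exponents are not meant to be sharp.

\begin{cor}[Ising chain with one contact]
\label{corising}
Assume A1, and let $H=-\sum_{j=1}^{n-1}\sigma^x_j\sigma^x_{j+1}-\sum_{j=1}^n\sigma_j^z$ and $G=\sigma_1^x$. Then $c\,n^{3/2}\leq\lambda^2\trel\leq C\,n^{10}$.
\end{cor}

{\bf Method.\ } Slow relaxation produces a large approximate eigenvector of $L$. Counting the bosons in the order of their positions shows that the incoming and outgoing fields are small on such a vector. The difference of these two fields is a time average of the commutator with $G$. We remove the average by the division argument of Wiener's Tauberian theorem. It follows that the vector is locally close to $X\Omega_\lambda$, where $X$ is a trial matrix for \eqref{delta}. This bounds the spectral density of $L$, and a semigroup argument turns the bound into exponential decay.

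Asymptotic fields and pull-through formulas are standard in scattering theory, see \cite{DG}. Incoming and outgoing reservoir modes were used to prove ergodicity of {\em classical} open systems at arbitrary coupling in \cite{JP2}. The principle that a damped evolution decays when the undamped one is observable comes from control theory \cite{Har}.

\section{Commutators and dynamics}

Assumptions A1 and A2 are in force throughout. By the Paley--Wiener theorem and the Sobolev inequality, uniformly in $0\leq s\leq\beta$,
\begin{equation}
|\kappa_s(x)|\leq C\e^{-2\theta|x|},\qquad \|\e^{2\theta|x|}\partial_x\kappa_s\|_{L^2}\leq C.
\label{kappa}
\end{equation}
Let $\cN$ be the number operator, $\langle x\rangle=(1+x^2)^{1/2}$ and $Q=1+\dd\Gamma(\langle x\rangle^2)$. For $\gamma\geq0$ set
$$
|\phi|_\gamma=\|\e^{\gamma\sqrt\cN}\phi\|,\qquad \|\phi\|_{(\gamma)}=|Q^{1/2}\phi|_\gamma .
$$
Let $\cS$ be the space of vectors for which all these norms are finite, and let $\cS_1=\{\psi\in\cS\cap\dom(L):L\psi\in\cS\}$. Since $\dom(L_0)\cap\dom(\cN^{1/2})$ is a core for $L_0$, we have $\cS\cap\dom(L)=\cS\cap\dom(L_0)$. We call an operator $Y$ on $\cS$ {\em tame} if for each $\gamma$ there are $\gamma'$ and $C$, universal apart from their dependence on $\gamma$, such that
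$$
|Y\phi|_\gamma\leq C|\phi|_{\gamma'},\qquad \|Y\phi\|_{(\gamma)}\leq C\|\phi\|_{(\gamma')}.
$$
We write $P_\rR=|\Omega_\rR\rangle\langle\Omega_\rR|$ and $\bar P_\rR=1-P_\rR$, and we identify $\cH_\sS$ with ${\rm Ran}P_\rR$.

\subsection{Two generators of the dynamics}

The operator $D=G-G_{\beta/2}$ on $\cH_\sS$ satisfies $\|D\|\leq2M$ and
$$
D\,X\Omega_\sS=[G,X]\Omega_\sS .
$$
It appears in the non-self-adjoint generator
\begin{equation}
K=L_0+\lambda\big(D\,a^*(\kappa)+G\,a(\kappa)-G_{\beta/2}\,a(\kappa_\beta)\big)
\label{K}
\end{equation}
of the type introduced in \cite{JP1} and used in \cite{MS}. We need both the commutator structure of $K$ and the self-adjointness of $L$. The two operators are linked by the series which defines the perturbed KMS state. For $0\leq s\leq\beta/2$ let
$$
V'(s)=G_s\big(a^*(\kappa_{\beta/2-s})+a(\kappa_{\beta/2+s})\big),
$$
which is $\e^{sL_0}G_0\Phi(\kappa_{\beta/2})\e^{-sL_0}$, and set
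\begin{equation}
E=\sum_{n\geq0}(-\lambda)^n\int_{0\leq s_1\leq\dots\leq s_n\leq\beta/2}V'(s_1)\cdots V'(s_n)\,\dd s .
\label{E}
\end{equation}
Applying the modular conjugation to the Dyson series of $\Omega_\lambda$ gives $E\Omega_0=\Omega_\lambda$.

\begin{prop}
\label{propE}
{\bf (a)} The operator $E$ is invertible on $\cS$. Let $E^\#$ be $E$, $E^{-1}$ or one of their adjoints $E^*$, $E^{-*}$. Then $E^\#$ and $\lambda^{-1}(E^\#-1)$ are tame, and $\|W^{\pm1}E^\#P_\rR\|\leq C$. For a universal $\gamma$,
\begin{equation}
\|[a(f),E]\phi\|\leq C\sup_{0\leq s\leq\beta/2}|\ip f{\kappa_s}|\ |\phi|_\gamma .
\label{aE}
\end{equation}

{\bf (b)} The operators $E^{\pm1}$ preserve $\cS\cap\dom(L_0)$, and $LE=EK$ on this space. For every matrix $X$ and every $t$, $E$ commutes with $\alpha^t(X)$ on $\cS$.
\end{prop}

The proof is in Appendix \ref{app}.

\subsection{Incoming and outgoing bosons}

Write \eqref{L} as $L=L_0+\lambda\sum_{\nu=1,2}F_\nu\Phi(h_\nu)$, where $(F_1,h_1)=(G,\kappa)$ and $(F_2,h_2)=(-G_0,\kappa_{\beta/2})$. A {\em word of duration $t$} is a contraction of the form
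$$
U=\e^{\ii t_nL}F_{\nu_n}\cdots\e^{\ii t_1L}F_{\nu_1}\e^{\ii t_0L},\qquad n\geq0,
$$
where the $t_j$ have a common sign and sum to $t$. Let $U^{\nu,r}$ be the word obtained by inserting a further factor $F_\nu$ at time $r$, counted from the right. For $I\subset\R$, let $\cN_I$ be the number of bosons with position in $I$.

\begin{prop}
\label{propU}
A word $U$ of duration $t$ preserves $\cS$. On $\cS$ it satisfies the pull-through formula
\begin{equation}
a(x)U=Ua(x-t)+\ii\lambda\sum_\nu\int_0^th_\nu(x-s)\,U^{\nu,t-s}\,\dd s
\label{pull}
\end{equation}
and the bound
\begin{equation}
\|U\phi\|_{(\gamma)}\leq C_\gamma\langle t\rangle^2\e^{C\gamma\sqrt{|t|}}\,\|\phi\|_{(3\gamma)},\qquad\gamma\geq0 .
\label{growth}
\end{equation}
Let $I=(x+t,\infty)$ if $t>0$ and $I=(-\infty,x+t)$ if $t<0$. Then, with $\pm={\rm sgn}\,t$,
\begin{equation}
\|(1+\cN_I)\,\e^{\ii tL}(\cN+1)^{-1}\|\leq C\,p_\pm(x),\qquad p_\pm(x):=1+\max\{0,\mp x\}.
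\label{front}
\end{equation}
\end{prop}

This is also proven in Appendix \ref{app}. By \eqref{pull} and \eqref{kappa}, the operators $\e^{-\ii tL}a(x+t)\e^{\ii tL}$ converge, as $t\to\pm\infty$, to the asymptotic fields
\begin{equation}
a_\pm(x)=a(x)+b_\pm(x),\qquad b_\pm(x)=\ii\lambda\sum_\nu\int_0^{\pm\infty}h_\nu(x+s)\,\e^{-\ii sL}F_\nu\e^{\ii sL}\,\dd s .
\label{apm}
\end{equation}
More precisely, the difference is a bounded operator which tends to zero in norm, locally uniformly in $x$. For $\psi\in\cS$, the vectors $a(x)\psi$ and $a_\pm(x)\psi$ are defined for almost all $x$. The case $\gamma=0$ of \eqref{growth} gives
\begin{equation}
\|b_\pm(x)^*\phi\|_{(0)}\leq C\e^{-\theta|x|}\|\phi\|_{(0)}\qquad\mbox{for }\pm x>0 .
\label{bpm}
\end{equation}

The asymptotic fields can also be expressed through the commutator $D$. Set $\widetilde a(x)=Ea(x)E^{-1}$, $\widetilde D=EDE^{-1}$ and $\widetilde D(s)=\e^{-\ii sL}\widetilde D\e^{\ii sL}$.

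\begin{prop}
For $\psi\in\cS_1$ and almost all $x$,
\begin{equation}
a_\pm(x)\psi=\widetilde a(x)\psi+\ii\lambda\int_0^{\pm\infty}\kappa(x+s)\,\widetilde D(s)\psi\,\dd s .
\label{yf}
\end{equation}
\end{prop}

\noindent{\bf Proof.\ } Let $f\in C_c^\infty(\R)$. By \eqref{K}, $[a(f),K]=a(uf)+\lambda\ip f\kappa D$, and hence $[\widetilde a(f),L]=\widetilde a(uf)+\lambda\ip f\kappa\widetilde D$ on $\cS_1$. Differentiation in $t$ gives
$$
\e^{-\ii tL}\,\widetilde a(f^t)\,\e^{\ii tL}\psi=\widetilde a(f)\psi+\ii\lambda\int_0^t\ip{f^s}\kappa\,\widetilde D(s)\psi\,\dd s .
$$
We have $\widetilde a(f^t)-a(f^t)=[E,a(f^t)]E^{-1}$. By \eqref{kappa}, \eqref{aE} and \eqref{growth}, this operator maps $\e^{\ii tL}\psi$ to a vector of norm $O(\e^{-2\theta|t|+C\sqrt{|t|}})$. So the left side tends to $a_\pm(f)\psi$ as $t\to\pm\infty$. The integral converges absolutely by the same estimates. \qed

The remaining analysis concerns the approximate eigenvectors
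\begin{equation}
\psi=T^{-1/2}\int_0^T\e^{\ii t(L-\omega)}\phi_0\,\dd t,\qquad \phi_0\in\cS,\quad\|\phi_0\|=1,\quad T\geq\lambda^{-2},\quad\omega\in\R .
\label{psi}
\end{equation}
They belong to $\cS_1$ and satisfy
\begin{equation}
\|(L-\omega)\psi\|\leq2|\lambda| .
\label{quasi}
\end{equation}
Although $\|\psi\|$ can be as large as $\sqrt T$, the asymptotic fields stay bounded on $\psi$ in the following sense.

\begin{prop}[Flux bound]
\label{propflux}
For almost all $x$, $\|(\cN+1)^{-1}a_\pm(x)\psi\|\leq C\,p_\pm(x)$.
\end{prop}

\noindent{\bf Proof.\ } For a unit vector $\Psi\in\cS$, let $j(z)=\|(1+\cN_{(z,\infty)})^{-1}a(z)\Psi\|$. In terms of the $n$-particle components $\Psi_n$,
\begin{equation}
\int_\R j(z)^2\dd z=\sum_n\int_{\R^n}\sum_{i=1}^n\big(1+\#\{l:x_l>x_i\}\big)^{-2}|\Psi_n|^2\,\dd x\leq\frac{\pi^2}6,
\label{order}
\end{equation}
because the inner sum equals $\sum_{i=1}^ni^{-2}$ almost everywhere.

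Take $\Psi=\e^{\ii RL}\phi_0$ with $R>T$, and let $f\in L^2$ have compact support. For $0\leq t\leq T$ put $y=R-t$. The adjoint of \eqref{front} gives
$$
\big\|(\cN+1)^{-1}\,\e^{-\ii yL}a(f^y)\e^{\ii yL}\,\e^{\ii tL}\phi_0\big\|\leq C\int|f(x)|\,p_+(x)\,j(x+R-t)\,\dd x .
$$
We take the norm in $L^2([0,T],\dd t)$, use Minkowski's inequality and \eqref{order}, and let $R\to\infty$. The result is
$$
\Big(\int_0^T\|(\cN+1)^{-1}a_+(f)\e^{\ii tL}\phi_0\|^2\dd t\Big)^{1/2}\leq C\int|f|\,p_+ .
$$
By the Cauchy--Schwarz inequality, the right side also bounds $\|(\cN+1)^{-1}a_+(f)\psi\|$. Lebesgue's differentiation theorem yields the claim for $a_+$. For $a_-$, use $\cN_{(-\infty,z)}$ and let $R\to-\infty$. \qed

\subsection{Approximate eigenvectors of $L$}

The next proposition is the core of the paper.

\begin{prop}
\label{propmain}
There is a universal non-decreasing function $B_0\geq1$ such that, if $\delta>0$, all vectors \eqref{psi} satisfy
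$$
\|Q^{-1/2}\bar P\psi\|\leq\frac{B_0(\Lambda)}{|\lambda|\,\delta}.
$$
If the cutoff is exponential, then $B_0(\Lambda)\leq C\e^{C\Lambda}$.
\end{prop}

\noindent{\bf Proof.\ } We split $\psi$ into a system part and a reservoir part,
$$
\xi=E^{-1}\psi,\qquad\chi=P_\rR\xi\in\cH_\sS,\qquad\psi_\sS=E\chi,\qquad\psi_\rR=E\bar P_\rR\xi=\psi-\psi_\sS .
$$
All these vectors are in $\cS$, and $\psi_\sS\in\cS_1$. Define the finite numbers
$$
d_\sS=|\lambda|\,\|D\chi\|+|\lambda|^{-1}\|(L_\sS-\omega)\chi\|,\qquad d_\rR=\|Q^{-1/2}\psi_\rR\|,\qquad\mu=1+d_\sS+d_\rR .
$$
Let $\chi^\perp$ be the component of $\chi$ orthogonal to $\Omega_\sS$. Since $D\Omega_\sS=L_\sS\Omega_\sS=0$, definition \eqref{delta} gives
\begin{equation}
|\lambda|\,\delta\,\|\chi^\perp\|\leq d_\sS .
\label{hautus}
\end{equation}
Our task is to bound $\mu$.

\medskip
{\em Step 1: an a priori bound on the commutator.} For $\phi\in\cS$ let $\zeta(s)=\lambda\ip\phi{\widetilde D(s)\psi}$. By \eqref{quasi}, $\e^{\ii sL}\psi$ differs from $\e^{\ii s\omega}(\psi_\sS+\psi_\rR)$ by a vector of norm at most $C|s|$. Hence
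$$
|\zeta(s)|\leq\|\phi\|\,\|\lambda ED\chi\|+C\,\|\widetilde D^*\e^{\ii sL}\phi\|_{(0)}\,(d_\rR+|s|).
$$
As $\widetilde D^*$ is tame, \eqref{growth} provides universal $\gamma_1\geq1$ and $C_1$ such that
\begin{equation}
|\zeta(s)|\leq C\mu\,v(s)\,\|\phi\|_{(\gamma_1)},\qquad v(s)=\e^{C_1\sqrt{|s|}} .
\label{apriori}
\end{equation}
The weight satisfies $v(s+s')\leq v(s)v(s')$.

\medskip
{\em Step 2: removing the time average.} Subtracting the two identities \eqref{yf} and using Proposition \ref{propflux}, we get a bound which does not contain $\mu$:
\begin{equation}
\Big|\int_\R\kappa(s-y)\zeta(s)\,\dd s\Big|\leq C\langle y\rangle\|(\cN+1)\phi\|\qquad\mbox{for almost all }y.
\label{avg}
\end{equation}
Fix a function $m$ with $\int m=1$ whose Fourier transform is supported in $[-1,1]$ and lies in the Gevrey class of order $3/2$. Then $|m(s)|\leq C\e^{-c|s|^{2/3}}$. For $R\geq1$ put $m_R(s)=Rm(Rs)$. Since $k>0$, we can write
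$$
m_R=\kappa*f_R,\qquad\hat f_R(u)=(2\pi)^{-1/2}\,\hat m(u/R)/k(u).
$$
The function $1/k$ is real analytic, so $\hat f_R$ is again a compactly supported Gevrey function of order $3/2$. Therefore $vf_R\in L^1$, which justifies the exchange of integrals below. Moreover $k$, $k'$ and $k''$ are bounded, so
\begin{equation}
\|\langle y\rangle f_R\|_{L^1}\leq C\|\hat f_R\|_{H^2}\leq C A(R),\qquad A(R):=R\Big(1+\max_{|u|\leq R}k(u)^{-3}\Big).
\label{AR}
\end{equation}

For $x\neq0$ let $w_x(s)={\rm sgn}(x)\,1_{\{sx>0\}}\,\kappa(x+s)$. By \eqref{kappa}, the integrals of $v$ against $\langle s\rangle|w_x(s)|\dd s$ and against the variation measure of $w_x$ are at most $C\e^{-\theta|x|}$. It follows that $\|v\,(w_x(\cdot-y)-w_x)\|_{L^1}\leq C|y|v(y)\e^{-\theta|x|}$, and so
$$
\|v\,(w_x-m_R*w_x)\|_{L^1}\leq CR^{-1}\e^{-\theta|x|}.
$$
We integrate $\zeta$ against $w_x-m_R*w_x$ using \eqref{apriori}. We integrate it against $m_R*w_x=\kappa*(f_R*w_x)$ using \eqref{avg} and \eqref{AR}. With the abbreviation
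$$
\eta_R=A(R)+\mu/R\ \geq1,
$$
this gives $|\int w_x\zeta|\leq C\eta_R\,\e^{-\theta|x|}\|\phi\|_{(\gamma_1)}$. Now use \eqref{yf} and Proposition \ref{propflux} with $\pm={\rm sgn}\,x$, so that $p_\pm(x)=1$. For $x$ outside a null set which does not depend on $\phi$, we obtain
\begin{equation}
|\ip\phi{\widetilde a(x)\psi}|\leq C\|(\cN+1)\phi\|+C\eta_R\,\e^{-\theta|x|}\|\phi\|_{(\gamma_1)} .
\label{step2}
\end{equation}

\medskip
{\em Step 3: the reservoir part, tested on regular vectors.} For $\phi\in\cS$ set $\phi_x=(\cN+1)^{-1}a(x)\phi$. Since $\cN=\int a^*(x)a(x)\dd x$, every $\Psi\in\cS$ satisfies
\begin{equation}
\ip\phi{\bar P_\rR\Psi}=\int\ip{\phi_x}{a(x)\Psi}\,\dd x .
\label{split}
\end{equation}
For $\Psi=\xi$ the integrand equals $\ip{E^{-*}\phi_x}{\widetilde a(x)\psi}$. We apply \eqref{step2}, the tameness of $E^{-*}$, and the elementary bounds
$$
\int|a(x)\phi|_\gamma\,\dd x\leq\sqrt\pi\,\|\phi\|_{(\gamma)},\qquad\int\|\phi_x\|_{(\gamma)}^2\,\dd x\leq\|\phi\|_{(\gamma)}^2 .
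$$
For a universal $\gamma_2$ and every $R\geq1$, this yields
\begin{equation}
|\ip\phi{\bar P_\rR\xi}|\leq C\eta_R\,\|\phi\|_{(\gamma_2)} .
\label{step3}
\end{equation}

\medskip
{\em Step 4: the bound on $d_\rR$.} We must pass from $\gamma_2$ to $\gamma=0$. By \eqref{K},
$$
(L-\omega)\psi_\sS=E\big((L_\sS-\omega)\chi+\lambda a^*(\kappa)D\chi\big),
$$
so $\|(L-\omega)\psi_\sS\|_{(\gamma)}\leq C_\gamma d_\sS$. Also $\|\lambda\widetilde D\psi_\sS\|\leq Cd_\sS$. Writing $\e^{\ii s(L-\omega)}\psi_\sS-\psi_\sS$ as the integral of its derivative and using \eqref{growth}, we get $\|\lambda\widetilde D(s)\psi_\sS\|\leq C\e^{C\sqrt{|s|}}d_\sS$. Since $\widetilde a(x)\psi_\sS=0$, formula \eqref{yf} shows that
\begin{equation}
\|a_\pm(x)\psi_\sS\|\leq C\e^{-\theta|x|}d_\sS\qquad\mbox{for }\pm x>0 .
\label{flat}
\end{equation}

Let $\phi\in\cS$ with $\|\phi\|_{(0)}=1$, and let $n\geq1$. Split $\phi=\phi'+\phi''$ into its parts with $\cN\leq n$ and $\cN>n$. By \eqref{step3},
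$$
|\ip{\phi'}{\psi_\rR}|=|\ip{E^*\phi'}{\bar P_\rR\xi}|\leq C\e^{C\sqrt n}\,\eta_R .
$$
For $\phi''$ we use \eqref{split} with $\Psi=\psi_\rR$, and insert
$$
a(x)\psi_\rR=a_\pm(x)\psi-a_\pm(x)\psi_\sS-b_\pm(x)\psi_\rR,\qquad\pm={\rm sgn}\,x .
$$
By Proposition \ref{propflux}, the first term contributes at most $C\int\|a(x)\phi''\|\dd x\leq C$. By \eqref{flat} and \eqref{bpm}, the other two contribute at most
$$
C(d_\sS+d_\rR)\int\e^{-\theta|x|}\|\phi''_x\|_{(0)}\,\dd x\leq Cn^{-1/2}\mu,
$$
because $\int\|\phi_x''\|_{(0)}^2\dd x\leq1/n$. Taking the supremum over $\phi$,
$$
d_\rR\leq C+Cn^{-1/2}\mu+C\e^{C\sqrt n}\big(A(R)+\mu/R\big).
$$
Choose first $n$ and then $R$, both universal, so that the coefficient of $\mu$ is at most $1/2$. We conclude that
\begin{equation}
\mu\leq C(1+d_\sS).
\label{step4}
\end{equation}

\medskip
{\em Step 5: the bound on $d_\sS$.} Let $R\geq1$ be arbitrary again. For $f,f'\in\{\kappa,\kappa_\beta,u\kappa\}$, estimate \eqref{step3} shows that the vectors $\xi_f=P_\rR a(f)\xi$ and $\xi_{f,f'}=P_\rR a(f)a(f')\xi$ have norm at most $C\eta_R$. From \eqref{K} we read off
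\begin{align*}
P_\rR(K-\omega)\xi&=(L_\sS-\omega)\chi+\lambda\big(G\xi_\kappa-G_{\beta/2}\xi_{\kappa_\beta}\big),\\
P_\rR a(\kappa)(K-\omega)\xi&=\lambda\|\kappa\|^2D\chi+(L_\sS-\omega)\xi_\kappa+\xi_{u\kappa}+\lambda\big(G\xi_{\kappa,\kappa}-G_{\beta/2}\xi_{\kappa,\kappa_\beta}\big).
\end{align*}
Since $(K-\omega)\xi=E^{-1}(L-\omega)\psi$, both left sides have norm at most $C|\lambda|$, by \eqref{quasi} and the tameness of $E^{-*}$. Let $\Pi_l$ be the spectral projection of $|L_\sS-\omega|$ for the interval $[0,l]$. The two equations give
\begin{equation}
\|(L_\sS-\omega)\chi\|\leq C|\lambda|\,\eta_R,\qquad|\lambda|\,\|\Pi_{\Lambda+1}D\chi\|\leq C(\Lambda+1)\,\eta_R .
\label{low}
\end{equation}

To treat the high frequencies, we claim that
\begin{equation}
\|(1-\Pi_{\Lambda+1})\,D\,\Pi_1\|\leq\delta/4 .
\label{high}
\end{equation}
The left side vanishes if $\Lambda=\Lambda_G$. In general, A2 gives $\|\e^{sL_\sS}D\e^{-sL_\sS}\|\leq2M$ for $s=\pm\beta/2$. Treating the two signs of $L_\sS-\omega$ separately, we see that the left side of \eqref{high} is at most $4M\e^{-\beta\Lambda/2}$. For the second value in \eqref{Lambda} this equals $\delta/4$, which proves the claim.

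Now $D\chi=D\chi^\perp$ and $\|(1-\Pi_1)\chi^\perp\|\leq\|(L_\sS-\omega)\chi\|$. So \eqref{hautus}, \eqref{low} and \eqref{high} imply $|\lambda|\,\|(1-\Pi_{\Lambda+1})D\chi\|\leq\frac14d_\sS+C\eta_R$. Together with \eqref{low} and \eqref{step4}, this gives
$$
d_\sS\leq\tfrac14d_\sS+C_2(\Lambda+1)\Big(A(R)+\frac{1+d_\sS}R\Big)
$$
for a universal $C_2\geq1$. We take $R=4C_2(\Lambda+1)$ and obtain
\begin{equation}
\mu\leq C(\Lambda+1)\,A\big(4C_2(\Lambda+1)\big).
\label{mu}
\end{equation}

\medskip
{\em Step 6: conclusion.} Since $E\Omega_0=\Omega_\lambda$, we have $\bar P\psi=\bar P(E\chi^\perp+\psi_\rR)$. Tameness gives $\|\Omega_\lambda\|_{(0)}\leq C$ and $1=\ip{E^{-*}\Omega_0}{\Omega_\lambda}\leq C\|\Omega_\lambda\|$. Hence $\|\bar P\phi\|_{(0)}\leq C\|\phi\|_{(0)}$, and
$$
\|Q^{-1/2}\bar P\psi\|\leq C\big(\|\chi^\perp\|+d_\rR\big)\leq\frac{C\mu}{|\lambda|\,\delta}.
$$
Here we used \eqref{hautus} and $|\lambda|\delta\leq C$. Both assertions now follow from \eqref{mu} and \eqref{AR}. \qed

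{\bf Remark.\ } The only property of $\Lambda$ we used is \eqref{high}. For finite-range chains, $\e^{sH}G\e^{-sH}$ is bounded uniformly in the length for every real $s$ \cite{A}. The left side of \eqref{high} then decays faster than any exponential in $\Lambda$. For such chains, and an exponential cutoff, any $p>2$ is therefore admissible in Theorem \ref{thm2}, with a constant depending on $p$ and on the local structure of $H$ and $G$.

\subsection{Proof of Theorem \ref{thm1}}

Set $\tau_0=B_0(\Lambda)^2/(\lambda^2\delta^2)$, and note that $\tau_0\geq c$. For $|y|\leq\pi/T$ we have $|T^{-1/2}\int_0^T\e^{\ii ty}\dd t|\geq\frac2\pi\sqrt T$. Since $\cS$ is dense, Proposition \ref{propmain} gives
$$
\|Q^{-1/2}\bar P\,1_I(L)\|^2\leq\tau_0|I|
$$
for all short intervals $I$, and then for all intervals by subadditivity. So $L$ is absolutely continuous on ${\rm Ran}\,\bar P$, and its kernel is spanned by $\Omega_\lambda$.

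Kato's smoothness theorem \cite[Theorem XIII.25]{RS} states that, for a bounded operator $Y$, the best constant in $\int_\R\|Y\e^{\ii tL}\Psi\|^2\dd t\leq C\|\Psi\|^2$ is $2\pi\sup_I\|Y1_I(L)\|^2/|I|$. Therefore
\begin{equation}
\int_\R\|Q^{-1/2}\e^{\ii tL}\bar P\Psi\|^2\,\dd t\leq2\pi\tau_0\|\Psi\|^2,\qquad\Psi\in\cH .
\label{kato}
\end{equation}
It remains to convert \eqref{kato} into exponential decay.

\medskip
{\bf (A) The deformed propagator is bounded.} Let ${\cal C}$ be the span of the vectors $\chi\otimes a^*(f_1)\cdots a^*(f_n)\Omega_\rR$ with compactly supported $f_i$. It is a core for $W^{\pm1}$ and is invariant under these operators. In a matrix element of $\e^{\ii tL}$ between two such vectors, move all annihilation operators to the right using \eqref{pull}. Then move the remaining creation operators to the left using the adjoint formula
$$
Ua^*(f)=a^*(f^t)U+\ii\lambda\sum_\nu\int_0^t\ip{h_\nu}{f^r}\,U^{\nu,r}\dd r .
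$$
For $t>0$ the result is the normal ordered expansion
\begin{equation}
\e^{\ii tL}=\sum_{p,q\geq0}\frac{(\ii\lambda)^{p+q}}{p!\,q!}\sum_{\nu,\nu'}\int_{[0,t]^{p+q}}U_t(s,r)\otimes\prod_{i=1}^pa^*\big(h_{\nu_i}^{s_i}\big)\ \e^{\ii tL_\rR}\prod_{j=1}^qa\big(h_{\nu'_j}^{-r_j}\big)\ \dd s\,\dd r .
\label{wick}
\end{equation}
As a form on ${\cal C}$, this sum is finite. The operator $U_t(s,r)$ is the compression to $\cH_\sS={\rm Ran}P_\rR$ of the word of duration $t$ with insertions $F_{\nu_i}$ at the times $t-s_i$ and $F_{\nu_j'}$ at the times $r_j$. In particular $\|U_t(s,r)\|\leq1$.

Conjugation by $W$ turns $\e^{\ii tL_\rR}$ into $\e^{\ii tL_\rR-\theta t\cN}$. It turns the functions $h_\nu^s$ and $h_\nu^{-r}$ into $\e^{-\theta x}h_\nu^s$ and $\e^{\theta x}h_\nu^{-r}$, whose norms are at most $C\e^{-\theta s}$ and $C\e^{-\theta r}$. From $(n+q)!/n!\leq2^{n+q}q!$ we get
$$
\Big\|2^{-\cN/2}\prod_{j=1}^qa(f_j)\Big\|\leq2^{q/2}\sqrt{q!}\,\prod_j\|f_j\| .
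$$
For $t\geq t_*$ we have $\e^{-\theta t\cN}\leq2^{-\cN}$. The conjugated integrand, including its prefactor, thus has norm at most
\begin{equation}
\frac{C^{p+q}}{\sqrt{p!\,q!}}\prod_i\e^{-\theta s_i}\prod_j\e^{-\theta r_j}.
\label{major}
\end{equation}
So the form $W\e^{\ii tL}W^{-1}$ on ${\cal C}$ defines an operator $Z(t)$, with $\|Z(t)\|\leq C$ for $t\geq t_*$. Taking closures shows that $\e^{\ii tL}$ preserves $\dom(W)$ and that $W\e^{\ii tL}=Z(t)W$ there. Consequently $Z(t)Z(t')=Z(t+t')$ for $t,t'\geq t_*$.

\medskip
{\bf (B) It converges in the mean.} In the series for $Z(t)$, replace $\e^{\ii tL_\rR-\theta t\cN}$ by $P_\rR$, and restrict all $s_i$ and $r_j$ to $[0,t/2]$. By the estimates leading to \eqref{major}, the error has norm at most $C\e^{-\theta t/2}$. In the remaining region,
$$
U_t(s,r)=P_\rR\,Y_s^*\,\e^{\ii tL}\,Y'_r\,P_\rR,
$$
where the contractions $Y_s$ and $Y_r'$ do not depend on $t$. They are ordered products of the operators $\e^{\ii s_iL}F_{\nu_i}\e^{-\ii s_iL}$ and $\e^{-\ii r_jL}F_{\nu'_j}\e^{\ii r_jL}$, respectively. With $\bar s=\max s_i$, the operator $Y_s$ is $\e^{\ii\bar sL}$ times a word of duration $-\bar s$. So \eqref{growth} gives $\|Q^{1/2}Y_sP_\rR\|\leq C\prod_i\langle s_i\rangle^4$, and \eqref{kato} gives
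\begin{equation}
\Big(\int_\R\|P_\rR Y_s^*\e^{\ii tL}\bar P\,Y_r'\chi\|^2\dd t\Big)^{1/2}\leq C\sqrt{\tau_0}\,\prod_i\langle s_i\rangle^4\,\|\chi\|,\qquad\chi\in\cH_\sS .
\label{multi}
\end{equation}
Define $Z_\infty$ by the same series, with $P_\rR$ in place of $\e^{\ii tL_\rR-\theta t\cN}$, with $P_\rR Y_s^*PY_r'P_\rR$ in place of $U_t(s,r)$, and with all integrals running over $[0,\infty)$. Restricting these integrals to $[0,t/2]$ again costs at most $C\e^{-\theta t/2}$. By \eqref{major}, \eqref{multi} and Minkowski's inequality,
\begin{equation}
\int_{t_*}^\infty\|(Z(t)-Z_\infty)\Psi\|^2\,\dd t\leq C\tau_0\|\Psi\|^2,\qquad\Psi\in\cH .
\label{L2}
\end{equation}

\medskip
{\bf (C) It converges exponentially.} We use Datko's argument \cite{Da}. By \eqref{L2}, $Z_\infty$ is the strong Ces\`aro limit of $Z(t)$. This implies $Z(t)Z_\infty=Z_\infty Z(t)=Z_\infty^2=Z_\infty$. By the mean ergodic theorem it also implies that $Z_\infty=WPW^{-1}$ as a form. The uniformly bounded family $\bar Z(t)=Z(t)-Z_\infty$ thus obeys $\bar Z(t)=\bar Z(t-s)\bar Z(s)$ for $t_*\leq s\leq t-t_*$. Therefore
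$$
(t-2t_*)\|\bar Z(t)\Psi\|^2\leq C\int_{t_*}^{t-t_*}\|\bar Z(s)\Psi\|^2\dd s\leq C\tau_0\|\Psi\|^2 .
$$
So $\|\bar Z(\tau)\|\leq\e^{-1}$ for $\tau=C_3\tau_0$, if the universal constant $C_3$ is large enough. Iteration gives $\|\bar Z(t)\|\leq C\e^{-t/\tau}$ for $t\geq t_*$. This is \eqref{decay}, with $B=C_3B_0^2$. \qed

\subsection{Proof of Theorem \ref{thm2}}

Let $\chi=X\Omega_\sS$. By Proposition \ref{propE}(b), $E\chi=X\Omega_\lambda$ and $E\alpha^t(X)\Omega_0=\alpha^t(X)\Omega_\lambda=\e^{\ii tL}E\chi$. Hence
$$
(\cT_tX)\Omega_\sS=P_\rR E^{-1}\e^{\ii tL}E\chi,\qquad\Tr(\rho_\infty X)\,\Omega_\sS=P_\rR E^{-1}PE\chi .
$$
It follows that $r(t)=\|P_\rR E^{-1}(\e^{\ii tL}-P)EP_\rR\|$. By Proposition \ref{propE}(a) and \eqref{decay}, this is at most $C$ for all $t$ and at most $C\e^{-t/\tau}$ for $t\geq t_*$. Since $\tau\geq c$, the upper bound on $r(t)$ follows. For the trace norm bound, use $|\Tr(\rho_0Y)|\leq\|\rho^{-1}\|^{1/2}\|Y\|_\beta$ with $Y=\cT_tX-\Tr(\rho_\infty X)$, and $\|X\|_\beta\leq\|X\|$.

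For the lower bound we first show that
\begin{equation}
\|P_\rR E^{-1}\e^{\ii tL}E\,a^*(\kappa)P_\rR\|\leq C|\lambda|\qquad\mbox{for all }t\geq0.
\label{extra}
\end{equation}
By Proposition \ref{propE}(a), replacing $E^{\pm1}$ by the identity costs at most $C|\lambda|$. The adjoint pull-through formula bounds the remaining term by $|\lambda|\sum_\nu\int_\R|\ip{h_\nu}{\kappa^r}|\dd r\leq C|\lambda|$. This proves \eqref{extra}.

Now let $(X,\omega)$ be a minimizer in \eqref{delta}. The time derivative of $\e^{-\ii t\omega}(\cT_tX)\Omega_\sS$ is
$$
\ii P_\rR E^{-1}\e^{\ii t(L-\omega)}E\,\big((L_\sS-\omega)\chi+\lambda a^*(\kappa)D\chi\big).
$$
By \eqref{extra}, its norm is at most $C\|(L_\sS-\omega)\chi\|+C\lambda^2\|D\chi\|=C\lambda^2\delta$. Since $\chi$ is a unit vector orthogonal to $\Omega_\sS$,
$$
r(t)\geq|\ip\chi{(\cT_tX)\Omega_\sS}|\geq1-C\lambda^2\delta\,t .
$$
This proves \eqref{red}, and \eqref{cheeger} follows because $\Lambda\leq\Lambda_G$. For an exponential cutoff, \eqref{Lambda} gives $B(\Lambda)\leq C\delta^{-C}$. \qed

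\subsection{Expanders and random matrices}

\noindent{\bf Proof of Corollary \ref{corexp}.\ } {\bf (a)} Here $\Lambda_G\leq2$, we may take $M=\e^{2\beta}$, and the norms $\|\cdot\|_\beta$ and $\|\cdot\|_2$ agree up to a factor $\e^{\beta}$. Taking $\omega=0$ in \eqref{delta} gives $\lambda^2\delta\leq Cg$. In view of \eqref{cheeger}, it remains to show that $\delta\geq cg^2$.

Let $(X,\omega)$ minimize \eqref{delta}, and rescale so that $\|X\|_2=1$. Then
$$
\epsilon:=\|[G,X]\|_2+\|[H,X]-\omega X\|_2\leq C\delta .
$$
For a self-adjoint matrix $Y$ and any matrix $F$ one has $\|[F,|Y|]\|_2\leq\|[F,Y]\|_2$, as is seen in an eigenbasis of $Y$ (compare \cite{AY}). Apply this to $Y=\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$, with $F=G\oplus G$ and with $F=H\oplus(H+\omega)$. Since $|Y|=|X^*|\oplus|X|$, both $|X|$ and $|X^*|$ lie within $2\epsilon/g$ of their common normalized trace. Hence $N^{-1}\Tr|XX^*-X^*X|\leq8\epsilon/g$, and
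$$
|\omega|\leq\epsilon+N^{-1}|\Tr(X^*[H,X])|=\epsilon+N^{-1}\big|\Tr\big(H(XX^*-X^*X)\big)\big|\leq C\epsilon/g .
$$
Because $\Tr(\rho X)=0$, the distance from $X$ to the scalars is at least $c$. So $cg\leq\epsilon+|\omega|\leq C\delta/g$, as required.

{\bf (b)} The norms of $H$ and $G$ concentrate at $2/3$, so both are at most $1$ with probability at least $1-C\e^{-cN}$. Since $cg^2\leq\delta\leq C$ and $\|\rho^{-1}\|\leq CN$, it is enough to prove that $g\geq c$. For random unitary matrices the analogous fact is due to Hastings \cite{Has}, who also relates spectral gaps to the expansion of projections. We give a direct argument.

For an orthogonal projection $\Pi$ of rank $1\leq r\leq N/2$, set
$$
q(\Pi)^2=\|(1-\Pi)H\Pi\|_{\rm HS}^2+\|(1-\Pi)G\Pi\|_{\rm HS}^2 .
$$
This is a sum of $4r(N-r)$ squares of independent centered Gaussians of variance $1/(18N)$. So $q(\Pi)\leq5\varepsilon\sqrt r$ has probability at most $(C\varepsilon)^{4r(N-r)}$. The projections of rank $r$ admit an $\varepsilon$-net in operator norm with at most $(C/\varepsilon)^{2r(N-r)}$ elements \cite{Sz}. If $\|H\|,\|G\|\leq1$, passing to the nearest point of the net changes $q$ by at most $4\varepsilon\sqrt r$. Fix a small absolute constant $\varepsilon$. A union bound shows that, with probability at least $1-C\e^{-cN}$, we have $q(\Pi)^2\geq\varepsilon^2r$ for all $r\leq N/2$ and all $\Pi$.

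Let $X$ be self-adjoint and traceless, with eigenvalues $x_i$. In an eigenbasis of $X$ set $w_{ij}=|H_{ij}|^2+|G_{ij}|^2$. This weighted graph has degrees at most $2$, and every set of $r\leq N/2$ vertices has boundary weight at least $\varepsilon^2r$. The discrete Cheeger inequality gives
$$
\|[H,X]\|^2_{\rm HS}+\|[G,X]\|_{\rm HS}^2=\sum_{i,j}w_{ij}(x_i-x_j)^2\geq c\,\varepsilon^4\sum_ix_i^2 .
$$
For a general traceless $X$, add the inequalities for its real and imaginary parts. \qed

\subsection{The Ising chain}

\noindent{\bf Proof of Corollary \ref{corising}.\ } The Jordan--Wigner transformation \cite{LSM} gives $H=\ii\sum_{l=1}^{2n-1}c_lc_{l+1}$ and $G=c_1$, with Majorana operators $c_l$. In terms of fermionic normal modes $b_1,\dots,b_n$,
$$
H=\sum_q\varepsilon_qb_q^*b_q+{\rm const},\qquad G=\sum_qg_q(b_q+b_q^*),
$$
where
$$
\varepsilon_q=4\cos\frac{\pi q}{2n+1},\qquad g_q=\frac2{\sqrt{2n+1}}\sin\frac{\pi q}{2n+1}.
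$$
So $\Lambda_G\leq4$ and $M\leq2\e^{4\beta}$. The centered occupation number of the mode $q=1$ commutes with $H$. Using it in \eqref{delta} gives $\delta\leq Cg_1\leq Cn^{-3/2}$.

Conversely, let $(X,\omega)$ minimize \eqref{delta}. The free evolution preserves $\|\cdot\|_\beta$, and $\|\e^{-\ii tH}X\e^{\ii tH}-\e^{-\ii t\omega}X\|_\beta\leq C|t|\delta$. As $D$ is bounded,
$$
\|[\e^{\ii tH}G\e^{-\ii tH},X]\|_\beta\leq C\langle t\rangle\delta .
$$
The frequencies $\pm\varepsilon_q$ are separated by at least $cn^{-2}$, and $g_q\geq cn^{-3/2}$. Integrating against a function whose Fourier transform is a bump of width $cn^{-2}$ isolates one frequency. This shows that the commutators of $X$ with $b_q$ and $b_q^*$ have norm at most $Cn^{7/2}\delta$.

Represent the modes by commuting qubits, with Pauli matrices $s_q^z=1-2b_q^*b_q$, $s_q^x=s_1^z\cdots s^z_{q-1}(b_q+b_q^*)$ and $s_q^y=\ii s^x_qs^z_q$. Multiplication by $s^z_q$ on either side is an isometry for $\|\cdot\|_\beta$, and multiplication by $b_q$ or $b_q^*$ is uniformly bounded. By the Leibniz rule, $\|[s_q^a,X]\|_\beta\leq Cn^{9/2}\delta$ for $a=x,y,z$.

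Let ${\cal E}_q$ be the orthogonal projection, for $\|\cdot\|_\beta$, onto the matrices acting trivially on qubit $q$. Comparing $X$ with $\frac14(X+\sum_as_q^aXs_q^a)$ gives $\|X-{\cal E}_qX\|_\beta\leq Cn^{9/2}\delta$. The state $\rho$ is a product over the qubits, so the ${\cal E}_q$ commute and their product annihilates $X$. Thus
$$
1=\|X\|_\beta^2\leq\sum_q\|X-{\cal E}_qX\|_\beta^2\leq Cn^{10}\delta^2 .
$$
Both bounds now follow from \eqref{cheeger}. \qed

\appendix

\section{Proofs of Propositions \ref{propE} and \ref{propU}}
\label{app}

\noindent{\bf Proof of Proposition \ref{propE}.\ } {\bf (a)} The inverse of $E$ is the series \eqref{E} with the order of the factors and the sign of $\lambda$ reversed. In all four series, each factor has the form $F(a^*(\kappa_s)+a(\kappa_{s'}))$, where $F$ acts on $\cH_\sS$ and $\|F\|\leq M$. We use the usual bound $\|a^\#(f)\phi\|\leq\|f\|\,\|(\cN+1)^{1/2}\phi\|$ and its weighted version
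$$
\|Q^{1/2}a^\#(f)\phi\|\leq2\|\langle x\rangle f\|\,\|(\cN+1)^{1/2}Q^{1/2}\phi\| .
$$
If $\phi$ has exactly $l$ bosons, the $n$th term of the series maps it to a vector with at most $l+n$ bosons. The norm $|\cdot|_\gamma$ of this vector is at most
$$
\e^{\gamma\sqrt l}\ \frac{(C|\lambda|\e^\gamma)^n(l+n)^{n/2}}{n!}\ \|\phi\| ,
$$
and the same holds with $Q^{1/2}$ inserted on both sides. Since $(l+n)^{n/2}\leq2^n(l^{n/2}+n^{n/2})$, the sum over $n\geq1$ is at most $C_\gamma|\lambda|\e^{C_\gamma\sqrt l}\|\phi\|$. Summing over $l$ with the Cauchy--Schwarz inequality proves tameness.

Conjugation by $W^{\pm1}$ multiplies the functions $\kappa_s$ by $\e^{\theta x}$ or $\e^{-\theta x}$. By \eqref{kappa}, the same estimate with $l=0$ bounds $W^{\pm1}E^\#P_\rR$. Finally, the commutator with $a(f)$ replaces one of the $n$ factors $V'(s)$ by $G_s\ip f{\kappa_{\beta/2-s}}$. This gives \eqref{aE}.

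{\bf (b)} Let $V(t)=\e^{\ii tL_0}G\Phi(\kappa)\e^{-\ii tL_0}$. The matrix factors of $V(t)$ and $V'(s)$ commute, because they act on opposite sides. The commutator of the field factors is
$$
\int_\R k(u)^2\e^{-\beta u/2}\big(\e^{(s-\ii t)u}-\e^{-(s-\ii t)u}\big)\dd u .
$$
It vanishes, since $k(u)^2\e^{-\beta u/2}$ is even. So $E$ commutes with all $V(t)$ and with all left multiplications. On observables, $\alpha^t$ is also implemented by $L_0+\lambda V(0)$. The Dyson series of the group generated by this operator converges on $\cS$, by the estimate of part (a). Hence $E$ commutes with $\alpha^t(X)$.

Since $u\kappa_s\in L^2$, the operator $V'(s)$ preserves the finite-particle vectors in $\dom(L_0)$, and $[L_0,V'(s)]=\partial_sV'(s)$ on them. Integrating $\sum_i\partial_{s_i}$ over the simplex in \eqref{E} leaves the two boundary terms $s_1=0$ and $s_n=\beta/2$. Summing over $n$,
$$
L_0E-EL_0=\lambda V'(0)E-\lambda EV'(\beta/2).
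$$
As $L_0$ is closed, this identity extends to $\cS\cap\dom(L_0)$, and $E$ preserves that space. The same argument applies to $E^{-1}$. We have $L=L_0+\lambda V(0)-\lambda V'(0)$ and $K=L_0+\lambda V(0)-\lambda V'(\beta/2)$, so $LE=EK$. \qed

\noindent{\bf Proof of Proposition \ref{propU}.\ } The Dyson series of $\e^{\ii tL}$ converges in all the norms $\|\cdot\|_{(\gamma)}$, by the estimate above with constants depending on $t$. So words preserve $\cS$. Commuting $a(f)$ through the series gives \eqref{pull}.

The $t$-dependence is controlled by factorial moments. For $I\subset\R$ let
$$
M_n^I(\phi)^2=\int_{I^n}\|a(x_1)\cdots a(x_n)\phi\|^2\dd x=\ip\phi{\cN_I(\cN_I-1)\cdots(\cN_I-n+1)\phi},
$$
and $M_n=M_n^\R$. By \eqref{kappa}, the last term of \eqref{pull} is an integral of words with total weight at most
$$
\varrho_t(x)=C\e^{-2\theta\,{\rm dist}(x,I_t)},
$$
where $I_t$ is the interval with endpoints $0$ and $t$. Apply \eqref{pull} to each of the $n$ annihilation operators in turn. Since words are contractions,
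\begin{equation}
M_n^I(U\phi)\leq\sum_{j=0}^n\binom nj\|\varrho_t\|_{L^2(I)}^{\,n-j}\,M_j(\phi).
\label{mom}
\end{equation}

For the sets $I$ in \eqref{front} we have $\|\varrho_t\|^2_{L^2(I)}\leq Cp_\pm(x)$. As $\|\cN_I\Psi\|\leq M_1^I(\Psi)+M_2^I(\Psi)$, estimate \eqref{front} follows from \eqref{mom}.

For $I=\R$ we have $\|\varrho_t\|\leq C(1+\sqrt{|t|})$. Set $S_\gamma(\phi)=\sum_n\gamma^nM_n(\phi)/n!$. Then \eqref{mom} gives $S_\gamma(U\phi)\leq\e^{\gamma\|\varrho_t\|}S_\gamma(\phi)$. These sums are comparable to our norms. On the one hand, $M_n(\phi)\leq\|\cN^{n/2}\phi\|\leq n!\,(2\gamma)^{-n}|\phi|_{2\gamma}$, so $S_\gamma(\phi)\leq2|\phi|_{2\gamma}$. On the other hand, $l^n\leq2^nl(l-1)\cdots(l-n+1)+(2n)^n$ for all integers $l\geq0$, so $|\Psi|_\gamma\leq S_{\sqrt2\gamma}(\Psi)+C_\gamma\|\Psi\|$. Hence every word of duration $t$ satisfies
\begin{equation}
|U\phi|_\gamma\leq C_\gamma\e^{C\gamma\sqrt{|t|}}\,|\phi|_{3\gamma}.
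\label{growth0}
\end{equation}
Finally, $\|\Psi\|_{(\gamma)}^2$ is equivalent to $|\Psi|_\gamma^2+\int\langle x\rangle^2|a(x)\Psi|_\gamma^2\,\dd x$. For $\Psi=U\phi$, insert \eqref{pull} and apply \eqref{growth0} to each word which occurs. The bounds $\langle x\rangle\leq2\langle t\rangle\langle x-t\rangle$ and $\|\langle x\rangle\varrho_t\|\leq C\langle t\rangle^2$ then give \eqref{growth}. \qed

\end{document}
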